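\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CP}{(\mathbb C,+)}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\title{An exotic affine three-space\\ with trivial Makar-Limanov invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a smooth contractible complex affine threefold $X$ on which
the group generated by the algebraic $\CP$-actions has an open orbit, and we
prove that $X$ is not isomorphic to $\CC^3$. Thus the Makar-Limanov
invariant does not characterize $\CC^3$ among contractible threefolds. The
variety $X$ is an explicit affine modification of $\CC^3$. We distinguish it
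from $\CC^3$ by a descent on valuations at infinity, based on mutations of
rank two and on complements of log surfaces.
\end{abstract}

\section{Introduction}

Let $X$ be a complex affine variety. The algebraic $\CP$-actions on $X$ are
the flows of the locally nilpotent derivations of its coordinate ring. The
functions invariant under all these actions form the {\em Makar-Limanov
invariant} of $X$. It is called {\em trivial} if it is equal to $\CC$, as is
the case for $\CC^n$. An {\em exotic $\CC^3$} is a smooth contractible
affine threefold which is not isomorphic to $\CC^3$.

By a theorem of Miyanishi \cite{Mi1}, a factorial affine surface with
trivial Makar-Limanov invariant is the plane. In dimension three, the
quotient of $\CC^3$ by a non-trivial $\CP$-action is a plane \cite{Mi2}.
Bonnet \cite{Bo} deduced from the topology of $\CC^3$ that the quotient map
is surjective, and Kaliman \cite{Ka2} then proved that free actions are
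translations. Kaliman and Saveliev \cite{KS} extended this theory to
contractible threefolds. It is therefore natural to ask whether $\CC^3$ is
the only contractible threefold with enough $\CP$-actions. The Koras--Russell
threefolds were shown to be exotic precisely because their invariant is
non-trivial \cite{ML,KML}. The closest general result is due to Kaliman
\cite{Ka1}: every exotic $\CC^3$ containing an open set of the form
$U\times\CC^2$ has a non-trivial invariant. In dimension four, the cylinder
over the Russell cubic has trivial invariant \cite{Du} and is even flexible
\cite{Po}, but these results do not decide whether it is exotic.

We show that the answer in dimension three is negative. Let $p,q,r$ be
coordinates on $\CC^3$. Put $G=r^4-pq$, and let $E$ be the curve in the
surface $G=0$ given by
$$p=u^4(1+u^5),\qquad q=(1+u^5)^3,\qquad r=u(1+u^5).$$
Denote by $\ord_E$ the order of vanishing at the generic point of $E$, and set
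$$B=\{f\in\CC[p,q,r][1/G]\ :\ \ord_E f\ge0\},\qquad X=\Spec B .$$

\begin{theorem}\label{one}
$X$ is a smooth, factorial, contractible affine threefold. The group
generated by its $\CP$-actions has an open orbit, on which it acts
$m$-transitively for every $m$. In particular, the Makar-Limanov invariant
of $X$ is trivial.
\end{theorem}

The variety $X$ is an affine modification of $\CC^3$ in the sense of
\cite{KZ}, and Theorem \ref{one} follows from a local computation, given in
section {\bf 3}. Our main result is the next one.

\begin{theorem}\label{two}
$X$ is not isomorphic to $\CC^3$.
\end{theorem}

As $X$ is dominated by $\CC^3$, it follows from \cite{KS} that every
non-trivial $\CP$-action on $X$ has quotient $\CC^2$, and that none of them
is free.

The proof of Theorem \ref{two} is a descent in the spirit of the Sarkisov
program \cite{Co}. We describe a family of coordinate systems on open
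subsets of $X$, called charts. They are related by Freudenburg's local slice
constructions \cite{Fr,Da}, which behave here like the mutations of a
cluster algebra of rank two. Assume that $B=\CC[x_1,x_2,x_3]$. Among certain
normalized degree functions attached to the charts, we choose one for which
$x_1$ and $x_2$ have the least possible degree. The leading part of
$\partial/\partial x_3$ defines a linear system of curves at infinity, from
which Shokurov's theory of complements produces a better degree function.
The numerical properties of $E$ force this function to come from a chart
again, and this is a contradiction. The tools are set up in sections
{\bf 4-5-6}, and the descent is carried out in section {\bf 7}. In section
{\bf 8}, we give a very similar curve for which the same construction yields
$\CC^3$.

\section{Some preliminary results}

A {\em degree} on a function field is a function $\nu=-\lambda\ord_D$, where
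$\lambda\in\QQ_{>0}$ and $D$ is a prime divisor on a normal model. For a
finite dimensional space $W$ of functions, $\nu(W)$ denotes the maximum of
$\nu$ on $W$. We extend $\nu$ to rational differential forms, by regarding
them as sections of the sheaf of forms with logarithmic poles along $D$.
Then $\nu(df)\le\nu(f)$ and $\nu(\eta\wedge\eta')\le\nu(\eta)+\nu(\eta')$.
If $t_1,t_2,t_3$ are independent generators of the field, then
\begin{equation}\label{toric}
\nu\Big(\frac{dt_1\wedge dt_2\wedge dt_3}{t_1t_2t_3}\Big)\le0 .
\end{equation}
Equality holds if and only if $\nu$ is {\em monomial} in the $t_i$, that is,
the degree of a Laurent polynomial is the largest degree of its terms.

On a normal affine threefold with a nowhere vanishing $3$-form $\omega$, we
put $A(\nu)=\nu(\omega)$. This is the opposite of a log discrepancy. A
non-zero locally nilpotent derivation $\delta$ defines a degree
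$\deg_\delta$, which vanishes on $\ker\delta\setminus\{0\}$ and satisfies
$A(\deg_\delta)=1$. We write $\bar f$ for the leading form of $f$ in
$\gr_\nu B$. Recall that $\delta$ induces a non-zero homogeneous locally
nilpotent derivation $\bar\delta$ of $\gr_\nu B$, which kills the leading
forms of the elements of $\ker\delta$.

Let $k$ be a field of characteristic zero, and consider a Danielewski
algebra $k[G,r,s]$, with the relation $Gs=\varphi(r)$ and $\deg\varphi\ge2$.
A {\em frame} is a triple $(G',r',s')$ obtained from $(G,r,s)$ by iterating
two operations. The first exchanges $G$ and $s$. The second replaces $(G,r)$
by $(\lambda G,\lambda'r+h(G))$, with $\lambda,\lambda'\in k^*$ and $h$ a
polynomial, and adjusts $s$ accordingly. A frame generates the algebra, with
a relation $G's'=\varphi'(r')$, where $\varphi'$ differs from $\varphi$ by a
scalar and an affine change of variable.

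We shall use the following results.
\begin{itemize}
\item[(A)] The kernel of a non-zero locally nilpotent derivation of a
Danielewski algebra is $k[G']$ for some frame (Daigle \cite{Da}).
\item[(B)] If $\partial\neq0$ is a locally nilpotent derivation of
$B=\CC[x_1,x_2,x_3]$, then $\ker\partial$ is a polynomial ring in two
variables \cite{Mi2}, and its ideal $\partial(B)\cap\ker\partial$ is
principal \cite{DK}. The second assertion rests on Bonnet's theorem.
\item[(C)] Let $(S,\Delta+Z)$ be a projective plt surface pair, where
$\Delta$ has coefficients of the form $1-1/m$, $Z\simeq\mathbb P^1$, and
$-(K_S+\Delta+Z)$ is nef and big. If the different on $Z$ is supported in at
most two points, then there is a reduced divisor $D\ge\Delta+Z$ such that
$K_S+D\sim0$ and $(S,D)$ is log canonical. This is the case $n=1$ of
\cite[Proposition 4.4.1]{Pr}.
\item[(D)] Every infinite sequence of monomial ideals in a fixed polynomial
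ring has an infinite non-increasing subsequence (Maclagan \cite{Mac}).
\end{itemize}
We also use adjunction, inversion of adjunction, Kawamata--Viehweg vanishing
and the existence of good log minimal models in dimension at most three
\cite{KM,KMM}.

\section{Proof of the first theorem}

\begin{lemma}\label{local}
The ring $B$ is finitely generated and $X$ is smooth. The map $X\to\CC^3$ is
an isomorphism over $G\ne0$. Over the surface $G=0$ its image is $E$. It is
a bundle of lines over $E\setminus\{0\}$, and its fibre over $0$ consists of
five disjoint lines.
\end{lemma}

\begin{proof}
Where $r\neq0$, the parameter on $E$ is $u=(r^3-p^2)/r^2$. The value $u=0$
gives the point $(0,1,0)$, where $r$ is a local parameter, and the five
roots of $1+u^5$ give the origin. So away from the origin, $E$ is a smooth
curve locally defined by $G=f=0$, and $X$ is locally defined by $tG=f$.

The formation of $B$ commutes with \'etale base change. At the origin, $E$
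has five branches $G=r-\lambda_i(p)p=0$, and the values $\lambda_i(0)$ of
$r/p=u^{-3}$ are distinct. We work over an \'etale neighbourhood of $p=0$ on
which the $\lambda_i$ are defined and pairwise distinct. Consider the smooth
threefold
$$N:\quad tz=\prod_{i=1}^5\,(w-\lambda_i(p)).$$
On $N$, put $r=t+pw$ and $f=\prod_i(r-\lambda_ip)$. Then $f=p^5tz+tg$, where
$g$ is homogeneous of degree $4$ in $(t,p)$ and $g\equiv t^4 \bmod p$. Put
$G=p^5z+g$ and $q=(r^4-G)/p$. These functions are regular on $N$, and they
define a map $(p,q,r)$.

This map is an isomorphism over $G\ne0$. Indeed $t=f/G$ and $w=(rG-f)/(pG)$
are regular there, because $rG-f$ is divisible by $p$. The function $z$ is
regular where $p\neq0$ or $t\neq0$, and this covers $G\ne0$. Over $p\neq0$,
$N$ is the modification $tG=f$. Finally, the set $p=G=0$ consists of the
five lines $p=t=0$, $w=\lambda_i(0)$, which are mapped to the origin. As
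they have codimension two, $N$ is the local model of $X$.
\end{proof}

The projection of $E$ to the $(p,r)$-plane has the equation
$\varphi=(r^3-p^2)^3-pr^5$. Put $\psi=r^4-G$. By Lemma \ref{local}, $p$ and
$G$ are non-associated primes of $B$, and
\begin{equation}\label{first}
B[1/p]=\CC[p^{\pm1},G,r,\varphi/G],\qquad B[1/G]=\CC[p,G^{\pm1},r,\psi/p].
\end{equation}
Hence $\omega=dp\wedge dG\wedge dr/(pG)$ is a nowhere vanishing form on $X$.

\begin{proof}[Proof of Theorem \ref{one}]
The open set $X^0=\{pG\neq0\}$ is $(\CC^*)^2\times\CC$, so $B$ is factorial.
The group $\pi_1(X^0)$ is generated by meridians of the two divisors at the
boundary, and their classes are independent. Thus $X$ is simply connected,
and $H_2(X^0)\to H_2(X)$ is onto. A generator of $H_2(X^0)$ bounds the solid
torus
$$|p|=\epsilon,\qquad |G|\le\epsilon',\qquad r=\lambda_1(p)p,\qquad t=0,$$
so $H_2(X)=0$. By Lemma \ref{local}, the Euler characteristic of $X$ is
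$0+(1-5)+5=1$. Since $X$ is affine, $H_3(X)$ is free and the higher groups
vanish. Therefore $X$ is acyclic, hence contractible.

The Jacobian derivations, relative to $\omega$, of the three pairs $(p,G)$,
$(p,\varphi/G)$ and $(q,G)$ preserve $B$. They are locally nilpotent by
(\ref{first}). The first two generically span the tangent spaces to the
fibres of $p$, and the third does not kill $p$. So there is an open orbit,
and the action on it is infinitely transitive by \cite{AFKKZ}.
\end{proof}

\section{Construction of charts}

\subsection{Seeds}

By a {\em curve} we mean a pair $(f,\rho)$ of non-constant polynomials in
one variable which generate the field of rational functions. A {\em seed}
is a pair of curves $(f,\rho)$, $(g,\sigma)$, of degrees $(a,b)$ and
$(c,d)$, such that $f$ divides $\rho^c$ and $g$ divides $\sigma^a$. We
consider three moves:
\begin{itemize}
\item the {\em swap} of the two curves;
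\item a {\em shear} $(f,\rho)\mapsto(\lambda f,\lambda'\rho+h(f))$, where
$\lambda,\lambda'\in\CC^*$ and $h(0)=0$;
\item the {\em mutation} $(f,\rho)\mapsto(\rho^c/f,\rho)$, which replaces
$a$ by $bc-a$.
\end{itemize}
The initial seed is $(u^4+u^9,u+u^6)$, $(v^4,v)$. Its degrees are
$(a,b,c,d)=(9,6,4,1)$. A seed obtained from it by these moves is called
{\em admissible}. A seed is {\em minimal} if no mutation lowers $a+c$, that
is, if $2a\le bc$ and $2c\le ad$.

\begin{lemma}\label{seeds}
Every move applied to an admissible seed yields a seed. Admissible seeds
satisfy $a,c\ge4$, $bd\ge6$, and
$$\theta:=1-\frac a{bc}-\frac c{ad}>0 .$$
A minimal admissible seed satisfies $\max(a,c)\,\theta>1$. Up to a swap,
either it has the degrees of the initial seed, or $c$ divides $d$ and a
shear by a monomial lowers $d$.
\end{lemma}

\begin{proof}
Say that a seed is reduced if $b<a$ and $d<c$. A shear with $h\neq0$ of a
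reduced seed replaces $b$ by a multiple of $a$. Let $\mathcal S$ be the set
of pairs of curves obtained from the initial seed by swaps, shears and
mutations which increase $a+c$. These moves preserve the two divisibility
conditions.

We claim that every element of $\mathcal S$ arises by shears from a reduced
seed with $a,c\geq4$ and $bd\ge6$. Moreover, up to a swap, this reduced seed
is either the initial one, or it satisfies $2c>ad$ and the mutation of its
second curve belongs to $\mathcal S$. Indeed, after an increasing mutation
of the second curve we have $2c>ad$, so $c>d$ and this curve is reduced.
Shearing the first curve to its reduced form commutes with this mutation,
and the claim follows by induction.

For the initial seed, both mutations increase $a+c$, after any shears. For
another reduced seed we have $bc>abd/2\ge3a$, so the mutation of the first
curve increases $a+c$, after any shears. If the second curve is sheared with
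$h\ne0$, its mutation replaces $c$ by at least $(a-1)c$. Otherwise its
mutation belongs to $\mathcal S$ by the claim. So $\mathcal S$ is closed
under all moves. We also see that the only reduced minimal seeds are the
rescalings and swaps of the initial one, which gives the last assertion.

For the initial degrees, $\max(a,c)\,\theta=13/8$. For a minimal seed with
$c\mid d$, we have $\theta\ge 1/2-1/a\ge1/4$, and $\max(a,c)\ge7$ because
$a+c\geq13$. Finally $abcd\,\theta$ is invariant under mutations, so
$\theta>0$ in all cases.
\end{proof}

\subsection{Charts}

Let $\varphi(F,r)$ and $\psi(G,r)$ be the equations, monic in $r$, of the
two curves of a seed. Then $\varphi(0,r)=r^a$. The Newton polygon of
$\varphi$ lies below the segment joining $r^a$ and $F^b$, and both these
terms occur. The same holds for $\psi$, with $r^c$ and $G^d$.

A {\em chart} is a triple $(F,G,r)$ in $B$, where $F,G$ are non-associated
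primes, such that for some admissible seed
$$B[1/F]=\CC[F^{\pm1},G,r,\varphi/G],\qquad
B[1/G]=\CC[F,G^{\pm1},r,\psi/F].$$
Thus $(p,G,r)$ is a chart. In any chart, $B$ consists of the elements of
$\CC[F^{\pm1},G^{\pm1},r]$ in which, for all $i,j>0$, the coefficient of
$F^{-i}$ is divisible by $\psi^i$ and that of $G^{-j}$ by $\varphi^j$. Up to
a constant, $\omega=dF\wedge dG\wedge dr/(FG)$. By (\ref{toric}),
\begin{equation}\label{lc}
A(\nu)\le\nu(r),\quad\text{with equality if and only if $\nu$ is monomial
in $(F,G,r)$.}
\end{equation}
If $\lambda\ne0$ and $h(0,0)=0$, then $(F,G,\lambda r+h(F,G))$ is a chart,
whose seed is obtained by shears.

Put $s=\varphi/G$ and $P=\CC[F,G,r,s]$. Let $C$ be the curve
$(G,r)=(g,\sigma)$ in the fibre $\{F=0,\ Gs=r^a\}$ of $\Spec P$. Then
$$B=\{f\in P[1/F]\ :\ \ord_Cf\ge0\},$$
and $P\cap FB$ is the ideal of $C$. This description does not depend on the
generators $G,r,s$ of $P$. In particular $(F,s,r)$ is a chart, whose seed is
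obtained by mutating the second curve. The next statement recognizes the
charts among all frames over $K=\CC(F)$. We write
$B_K=B\otimes_{\CC[F]}K$, and we call an element of $B$ {\em primitive} if
no $F-\gamma$, $\gamma\in\CC$, divides it.

\begin{proposition}\label{recog}
Let $(F,G,r)$ be a chart and $(G',r',s')$ a frame of $B_K$, with
$G',r'\in B$ and $G'$ primitive. Write
$dF\wedge dG'\wedge dr'=\Pi(F)\,G'\omega$. If $\deg\Pi\le1$, then
$(F,G',\lambda r'+\lambda')$ is a chart for some constants
$\lambda\ne0$, $\lambda'$.
\end{proposition}

\begin{proof}
Scale $s'$ so that it is primitive in $B$. Define a bracket by
$dF\wedge df\wedge df'=\{f,f'\}F\omega$, normalized by $\{G,r\}=G$. It
preserves $P$, and it is non-degenerate on the smooth part of each fibre
$P_\gamma=P/(F-\gamma)$. By Lemma \ref{seeds}, the first two members of any
frame of $P_0$ are non-constant on $C$. By (A), it follows that:
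\begin{itemize}
\item[$(*)$] a non-zero locally nilpotent derivation of $P_0$ does not
stabilize $C$, and no non-zero element of its kernel vanishes on $C$.
\end{itemize}

{\em Step 1: $G',s'\in P$.} The derivation $D=F\{G',\cdot\}$ of $B$ is
locally nilpotent. Let $k$ be maximal with $D(P)\subset F^kP$. If $k\le0$,
then $F^{-k}D$ preserves $P\cap FB$, and its reduction modulo $F$
contradicts $(*)$. So $\{G',P\}\subset P$. If $G'$ had a pole of order $j>0$
along $F=0$ in $\Spec P$, the reduction of $F^jG'$ would be central for the
bracket, hence a non-zero constant. But it vanishes on $C$. So $G'\in P$,
and likewise $s'\in P$.

{\em Step 2.} Put $h=Fr'/\Pi$, so that $\{G',h\}=G'$. After localizing at
the prime $(F)$ of $\CC[F]$, we have $h\in B$. We show that $h\in P$ in this
localization. Let $j\ge0$ be its pole order. Write $G'=\ell(F)+F^kG''$,
where $G''\in P$ is non-constant modulo $F$. Then
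$\{G'',F^jh\}=F^{j-k}G'$, so $j\ge k$. If $j>k$, the reduction of $F^jh$
vanishes on $C$ and is killed by $\{G'',\cdot\}$, against $(*)$. If $j=k>0$,
a bracket on $P_0$ is the non-zero constant $\ell(0)$. This is impossible,
since all brackets vanish at the singular point. Hence $j=0$.

{\em Step 3.} Let $\gamma$ be a value at which $h$ has no pole. We claim
that the reductions of $G',h,s'$ form a frame of $P_\gamma$. By (A) there is
a frame $(g_1,h_1,s_1)$, with $\{g_1,h_1\}=g_1$ and $g_1s_1=\varphi_1(h_1)$,
such that $G'$ reduces to a polynomial in $g_1$. The equation $\{G',h\}=G'$
forces this polynomial to be a monomial of some degree $m\ge1$. It also
forces $mh-h_1\in\CC[g_1]$, and we may assume $h_1=mh$. Now $G's'$ reduces
to a non-zero polynomial in $h_1$ of degree at most $a$. It is divisible by
$g_1^m$, hence by $\varphi_1(h_1)^m$. So $m=1$, and the claim follows.

For $\gamma=0$ we find that $h$ is non-constant on $C$. So $\Pi(0)=0$, and
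after scaling $r'$ we have $h=r'\in P$. Step 3 now applies to every
$\gamma$. It shows that $P=\CC[F,G',r',s']$, with a relation
$G's'=\varphi'(F,r')$ which we may take monic in $r'$. As $\{G',r'\}=G'$,
the roots of $\varphi'$ differ from those of $\varphi$ by a sign and a
translation in $K$. Both polynomials are monic over $\CC[F]$, so the
translation lies in $\CC[F]$. Adding a constant to $r'$, we make it vanish
at $0$. The first curve has then been sheared. The second curve is $C$,
expressed in another frame of $P_0$, so it has undergone shears and
mutations. The new seed is therefore admissible.
\end{proof}

\section{Monomial degrees}

Fix a chart. Mutations give a {\em chain} of charts $(F_n,F_{n+1},r)$,
$n\in\mathbb Z$, where $F_0=F$, $F_1=G$ and
$$F_{n-1}F_{n+1}=\varphi_n(F_n,r).$$
Let $e_n$ and $b_n$ be the degrees of $\varphi_n$ in $r$ and in $F_n$. Then
$e_0=a$ and $e_1=c$. The $b_n$ are alternately $b$ and $d$, and
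$e_{n-1}+e_{n+1}=b_{n+1}e_n$.

By (\ref{lc}), all charts of the chain have the same monomial degrees. Those
with $\nu(r)=1$ are the rational points of a plane. Put $w_n=\nu(F_n)$ and
$y_n=e_n/b_n-w_n$. Then
\begin{equation}\label{rec}
w_{n-1}+w_{n+1}=\max(e_n,b_nw_n),\qquad y_{n-1}+y_{n+1}=b_n\min(0,y_n).
\end{equation}
The {\em centre} $\nu_0$ of the chain is the point where all the $y_n$
vanish. The {\em sector} of the chart $(F,G,r)$ is the rectangle
$$0\le w_0\le a/b,\qquad 0\le w_1\le c/d .$$
A point of the sector is {\em positive} if $w_0,w_1>0$.

The next lemma is the place where the choice of $E$ matters.

\begin{lemma}\label{low}
Let $\nu$ be a positive point of the sector. Then $\nu>0$ on
$B\setminus\CC$. Every $f\in B$ with $\nu(f)\le1$ has the form
$\lambda r+h(F_n,F_{n+1})$ for some $n$, some $\lambda\in\CC$ and some
polynomial $h$.
\end{lemma}

\begin{proof}
Order the Laurent monomials by $\nu$, and break ties with a generic interior
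point of the sector. The leading terms of $\varphi$ and $\psi$ are $r^a$ and
$r^c$. So the leading monomial $m=r^NF^{-i}G^{-j}$ of an element of $B$
satisfies
$$N\ge\max(0,ci,aj).$$
The extremal rays of this cone are given by $F$, $G$ and $r^{ac}F^{-a}G^{-c}$.
Their degrees are positive, since $\theta>0$. This proves the first
assertion, and shows that only finitely many such $m$ have $\nu(m)\le1$.

By (\ref{rec}) and induction, the leading monomials $m_n$ of the $F_n$ satisfy
$$m_{-1}=r^a/G,\qquad m_2=r^c/F,\qquad m_{n-1}m_{n+1}=m_n^{b_n}\quad(n\ne0,1).$$
Their exponents $(i,j)$ are the denominator vectors of a cluster algebra of
rank two (see \cite{SZ}). Two consecutive vectors form a basis of
$\mathbb Z^2$. Since $bd>4$, the cones which they span cover all lattice
points outside the cone
\begin{equation}\label{imag}
i,j>0,\qquad di^2-bd\,ij+bj^2\le0 .
\end{equation}

If $(i,j)$ satisfies (\ref{imag}), then
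$\nu(m)\ge\ell:=\max(ci,aj)-ia/b-jc/d$. Both $\ell$ and (\ref{imag}) are
invariant under the mutation $(j,c)\mapsto(di-j,\,ad-c)$, and under the
symmetric one. Passing to a minimal seed, Lemma \ref{seeds} gives
$\ell\ge\max(ci,aj)\,\theta>1$.

So if $\nu(m)\le1$, then $m=r^Mm_n^km_{n+1}^l$ with $k,l\ge0$. For $n\geq1$,
$m_n$ is a Laurent monomial in $G$ and $r^c/F$, so $M=N-ci\ge0$. Similarly
$M=N-aj\geq0$ for $n\le-1$, and $M=N\geq0$ for $n=0$. Hence $m=r$ or $M=0$.
Subtracting leading terms, we write $f$ as $\lambda r$ plus a polynomial in
those $F_n$ for which $w_n\le1$.

It remains to exclude $w_k,w_l\le1$ with $l\ge k+2$. In that case
$w_{k+2}\ge3$ and $w_{l-2}\ge3$, by (\ref{rec}). The sequence
$z_n=\sqrt{b_n}\,w_n$ is convex, because $z_{n-1}+z_{n+1}\ge\sqrt{bd}\,z_n$.
So $z_{k+2}>z_k$ implies $z_l>z_{l-2}$, which is a contradiction.
\end{proof}

If some $y_n$ is non-negative, then so is $y_{n-1}$ or $y_{n+1}$. The cones
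$y_n,y_{n+1}\ge0$ have apex $\nu_0$. They accumulate only on the two rays
bounding the cone where all the $y_n$ are negative. These rays are
irrational, since $bd(bd-4)$ is not a square.

\begin{lemma}\label{bad}
Let $\nu$ be a monomial degree with $\nu(r)=1$ and all $y_n<0$. Then
$\nu\ge\nu_0$ on $B$. Consequently, a monomial degree with $\nu(r)=1$ which
is non-negative on $B\setminus\{0\}$ either lies in a sector of the chain or
dominates $\nu_0$.
\end{lemma}

\begin{proof}
The numbers $t_n=-y_n$ are positive rationals with bounded denominators.
Choose the chart for which $t_0+t_1$ is minimal, so that $t_2\ge t_0$ and
$t_{-1}\ge t_1$. Let $\bar f$ be the $\nu_0$-leading form of $f\in B$. We
need a term $r^NF^kG^l$ of $\bar f$ with $kt_0+lt_1\ge0$.

Let $-i$ and $-j$ be the least exponents of $F$ and $G$ in $\bar f$. If
$i,j\le0$, any term will do. Otherwise we may assume by symmetry that $i>0$
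and $it_0\ge jt_1$. The coefficient of $F^{-i}$ is divisible by
$\bar\psi^{\,i}$, and $\bar\psi$ contains both $r^c$ and $G^d$. So there is
a term with $k=-i$ and $l\ge di-j$. It satisfies
$kt_0+lt_1\ge it_2-jt_1\ge0$.
\end{proof}

We need a second family of degrees. Let $(G',r',s')$ be a frame of $B_K$,
where $K=\CC(F)$. A {\em frame degree} is a degree which is trivial on $K$
and monomial in $G',r'$, with $\nu(r')=1$ and $0\le\nu(G')\le a$. It is
{\em interior} if $0<\nu(G')<a$. Frame degrees satisfy $A(\nu)=1$, and the
non-positive points of the sectors are frame degrees. For an interior one,
writing $\bar G'=\alpha^a$ and $\bar r'=\alpha\beta$, we have
$\gr_\nu B_K=K[\alpha^a,\alpha\beta,\beta^a]$.

\section{Construction of complements}

Let $R$ be either $\CC$, or $\CC[F]$ for some chart. Let $\nu$ be a degree
with $A(\nu)>0$, trivial on $R$ and positive on $B\setminus R$. We call
$\nu$ {\em isolated} if there are finite dimensional spaces $W_i\subset B$
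and numbers $t_i\in\QQ_{>0}$ such that
\begin{equation}\label{isol}
A(\kappa)\le\sum t_i\,\kappa(W_i)
\end{equation}
for every degree $\kappa$ which is non-positive on $R$, with equality
exactly for the multiples of $\nu$. This need only be checked on the
finitely many divisors of a log resolution.

\begin{lemma}\label{sectisol}
A positive point $\nu$ of a sector is isolated, with $R=\CC$.
\end{lemma}

\begin{proof}
Let $W_0$ be spanned by $1$ and by powers of $F_{-1},F_0,F_1,F_2$ having the
same $\nu$-degree $N$. These elements contain powers of $r^a/G$, $F$, $G$
and $r^c/F$ among their terms of degree $N$. So $\kappa(W_0)>N\kappa(r)$ for
every monomial $\kappa$ which is not a multiple of $\nu$. By (\ref{lc}), the
combination $(1-\epsilon)\kappa(r)+\epsilon\,\kappa(W_0)/N$ works for small
$\epsilon$.
\end{proof}

\begin{lemma}\label{model}
Let $\nu$ be isolated. Then $X=Y\setminus S$, where $Y$ is $\QQ$-factorial
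and projective over $R$, and $S$ is an ample prime divisor defining $\nu$.
The pair $(Y,S)$ is plt, and every divisor on $S$ is $\QQ$-linearly
equivalent to a multiple of $L=S|_S$.
\end{lemma}

\begin{proof}
Represent the right side of (\ref{isol}) by a $\QQ$-divisor $\mathcal D$,
made of general members of the $W_i$. Take a log resolution, projective over
$R$, on which $\nu$ appears. Let $E_i$ be its divisors which lie at infinity
or are exceptional over $X$. Then
$$K+\mathcal D+\sum E_i\sim_\QQ\sum a_iE_i,$$
where $a_i$ is the difference of the two sides of (\ref{isol}) for
$\kappa=-\ord_{E_i}$. So $a_i>0$, except for the divisor of $\nu$. Every
section of a multiple of $\sum a_iE_i$ belongs to $R$. A good minimal model
$Y$ over $R$ therefore contracts exactly the $E_i$ with $a_i>0$, and the
remaining divisor $S$ gives a plt pair. As $B$ is factorial, $S$ generates
the class group, so it is ample. Then $Y\setminus S$ is affine and agrees
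with $X$ in codimension one, so it is $X$.

Since $X$ is contractible, $H^2_c(Y,\QQ)\simeq H^2_c(S,\QQ)$. Moreover
$-(K_Y+S)$ is a positive multiple of $S$, so $H^i(\mathcal O_Y)=0$ for
$i>0$. If $R=\CC$, we get $b_2(S)=b_2(Y)=1$, and $S$ is a rational surface
with quotient singularities. The last assertion follows.

If $R=\CC[F]$, a class in $H^2_c(Y,\QQ)$ vanishes on the general fibre of
$F$. Near any fibre, a multiple of it comes from a line bundle which is
trivial on the neighbouring fibres. The fibres of $Y$ are reduced and
irreducible, so this bundle is trivial. Hence all classes in $H^2_c(S,\QQ)$
vanish on every fibre of the $\mathbb P^1$-fibration $S\to\CC$. A reducible
fibre would carry a non-zero class of total degree zero, and such a class
extends with compact support. So all fibres are irreducible, which again
gives the assertion.
\end{proof}

Normalize $\nu=-\ord_S$, put $A_0=A(\nu)$, and let $\Delta$ be the different
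on $S$. By vanishing and adjunction,
$$T=\gr_\nu B=\bigoplus_{n\ge0}H^0(S,\lfloor nL\rfloor),\qquad
K_S+\Delta\sim-A_0L .$$
So $T$ is a normal klt cone, on which $\omega$ induces a nowhere vanishing
form $\bar\omega$. A divisor $Z$ over $S$, or over a compactification of
$S$, defines a $\CC^*$-invariant degree $\xi$ on $T$, up to adding a
multiple of the grading. For $g\in T_n$, the log discrepancy of $Z$ for the
pair $(S,\Delta+\frac{A_0}n\operatorname{div}g)$ is
\begin{equation}\label{disc}
\frac{A_0}{n}\,\xi(g)-A(\xi).
\end{equation}
We take this as the definition when $Z$ lies over $F=\infty$.

On a model of $Y$ where $Z$ is a curve on $S$, the monomial valuations along
$Z$ give degrees $\nu_\epsilon$ on $B$. For small rational $\epsilon>0$,
they satisfy
\begin{equation}\label{lift}
A(\nu_\epsilon)=A_0+\epsilon A(\xi),\qquad
\nu_\epsilon(f)\ge\nu(f)+\epsilon\,\xi(\bar f).
\end{equation}
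For any given $f$, equality holds when $\epsilon$ is small enough. Sections
of $nL$ vanish along $Z$ to order $O(n)$. So we may choose $\xi\ge0$ on $T$,
and then $\nu_\epsilon\ge0$ on $B\setminus\{0\}$.

\begin{proposition}\label{comp}
Let $\delta\ne0$ be a locally nilpotent derivation of $B$, and let
$W\subset\ker\delta$ be finite dimensional with $\nu(W)>0$. Assume one of
the following:
\begin{itemize}
\item[(a)] $\nu$ is a positive point of a sector;
\item[(b)] $\nu$ is an isolated interior frame degree over $\CC(F)$, and
$\bar\delta F\ne0$.
\end{itemize}
Then there is an element $r''\in B$ with $\nu(r'')=A(\nu)$, which is killed
by no non-zero locally nilpotent derivation. There is also a degree $\nu'$,
non-negative on $B\setminus\{0\}$, such that
$$\nu'(r'')=A(\nu')>0,\qquad \frac{\nu'(W)}{A(\nu')}<\frac{\nu(W)}{A(\nu)} .$$
In case (b), we have moreover $\nu'(F)>0$.
\end{proposition}

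\begin{proof}
{\em Step 1: a mobile linear system.} The ring $\ker\bar\delta$ is graded
and factorially closed. It has transcendence degree two, and its part of
degree zero is $\CC$. By Lemma \ref{model}, every curve in $S$ is the zero
set of a homogeneous element of $T$. So $\ker\bar\delta$ contains two
homogeneous elements of positive degree, whose zero sets have no common
curve. Let $\Lambda\subset T_n$ be spanned by suitable powers of these two
elements, and of the leading forms of the elements of maximal degree in a
basis of $W$. Let $\Theta$ be $A_0/n$ times the average of many general
members of $\Lambda$. Then $K_S+\Delta+\Theta\sim_\QQ0$, and the strict
transform of $\Theta$ on any projective model is nef. For
$\xi=\deg_{\bar\delta}$ and $g\in\Lambda$, the number (\ref{disc}) is $-1$.

{\em Step 2: case (a).} The log canonical threshold $t$ of $\Theta$ on
$(S,\Delta)$ is less than $1$, and the corresponding centres are points. By
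the usual tie-breaking, it is computed by a plt blow-up $\pi:S'\to S$ of a
point $x$, with exceptional curve $Z$. Denoting strict transforms by primes,
the divisor
$$-(K_{S'}+\Delta'+Z)\equiv(1-t)\pi^*\Theta+t\Theta'$$
is nef and big.

We claim that, near $x$, the pair $(S,\Delta)$ is a quotient of $\CC^2$ by a
diagonal group. It is the quotient of a Du Val singularity $\Sigma$,
transversal to the orbit over $x$ in $T$, by the cyclic stabilizer of this
orbit. Suppose that $\bar r(x)\ne0$. Since $\bar G\bar s=\bar\varphi$, one
of $\bar F,\bar G$ does not vanish at $x$, say $\bar F$. Then $\Sigma$ is
given by $Gs=\bar\varphi(1,r)$, with a diagonal action, and the claim holds.
Suppose that $\bar r(x)=0$. By (\ref{lc}) and (\ref{lift}), the pair
$(\Sigma,\operatorname{div}\bar r)$ is log canonical. So $\Sigma$ is either
smooth, or of type $A_k$ with toric boundary $\operatorname{div}\bar r$. The
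stabilizer preserves $\bar\omega/\bar r$, so it cannot exchange the two
branches of this boundary. The claim follows.

On $\CC^2$, the plt blow-up becomes an equivariant weighted blow-up. Hence
the different on $Z$ is supported in at most two points.

{\em Step 3: case (b).} Here $\deg_{\bar\delta}F>0$. Among the divisors $Z$
over $F=\infty$, minimize the log discrepancy for $(S,\Delta+\Theta)$
divided by $\ord_Z(1/F)$. The minimum is attained, since the pair is klt on
the generic fibre, and it is negative. By tie-breaking, and by contracting
the other components of the fibre at infinity, we obtain a compactification
$S'=S\cup Z$. The curve $Z$ attains the minimum, and $(S',\Delta'+Z)$ is
plt. If $e<0$ is its log discrepancy, the divisor
$-(K_{S'}+\Delta'+Z)\equiv\Theta'-eZ$ is nef and big.

The generic fibre of $T$ is toric, so the horizontal part of $\Delta$
consists of at most two sections. Let $m$ be the multiplicity of the fibre
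$Z$. A base change of order $m$, followed by normalization, gives a plt pair
with reduced fibre. This is a $\mathbb P^1$-bundle, in which the sections
are disjoint. The Galois group fixes the points where they meet the special
fibre. So the different on $Z$ is again supported in at most two points.

{\em Step 4.} In both cases, (C) gives a $2$-form on $S'$ with divisor $-D$,
where $D\ge\Delta'+Z$ is log canonical. This form is the residue of
$\bar\omega/g$ for some $g\in T_{A_0}$. So $\xi'(g)\ge A(\xi')$ for all
invariant degrees $\xi'$, with equality for the degree $\xi$ of $Z$. Choose
$r''\in B$ with leading form $g$. If a locally nilpotent derivation
$\partial\neq0$ killed $r''$, then $\xi'=\deg_{\bar\partial}$ would violate
this inequality. Finally, $Z$ has negative log discrepancy for
$(S,\Delta+\Theta)$, that is, $\xi(\Lambda)/n<A(\xi)/A_0$. By (\ref{lift}),
$\nu'=\nu_\epsilon$ has the required properties.
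\end{proof}

\section{Proof of the second theorem}

Assume that $B=\CC[x_1,x_2,x_3]$. Let $\delta=\partial/\partial x_3$, and
let $W$ be spanned by $1,x_1,x_2$. For every chart, $\delta F\ne0$.
Otherwise (A) would give $B_K=K[G'][x_3]$ for some frame, whereas the curve
$G'=0$ is geometrically reducible.

Let $\mathcal C$ be the set formed by the rational points of the sectors and
by the frame degrees, for all charts. We have $A=1$ on $\mathcal C$. We
shall prove that $\nu(W)$ has a minimum on $\mathcal C$, and then that no
point of $\mathcal C$ can realize it.

\subsection{Existence of a minimum}

For a finite non-empty set $M\subset\mathbb N^4$ and
$c,c'\in\mathbb N\cup\{\infty\}$, put
$$\mu(M,c,c')=\sup_v\ \min_{m\in M}\ \langle m,v\rangle .$$
Here $v\in\mathbb R_{\ge0}^4$ is subject to $v_3+v_4=1$ and
$v_1+v_2\le\min(c'v_3,cv_4)$, and an infinite coefficient imposes no
condition. This number does not decrease when $c,c'$ increase, or when the
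monomial ideal generated by $M$ shrinks. By (D), these numbers contain no
infinite strictly decreasing sequence. The same is true of the set $\Gamma$
obtained by adjoining $\frac12\mathbb N$.

\begin{lemma}\label{min}
For every $\nu\in\mathcal C$, there is $\nu_1\in\mathcal C$ with
$\nu_1(W)\le\nu(W)$ and $\nu_1(W)\in\Gamma$. Hence $\nu(W)$ has a minimum on
$\mathcal C$.
\end{lemma}

\begin{proof}
On the monomial degrees of a given chart or frame, $\nu(W)=\nu(f)$ for a
general $f\in W$. This is a convex, rational, piecewise linear function.

Consider first a chain. The set where $\nu(W)<\nu_0(W)$ spans an open
rational cone with apex $\nu_0$. By Lemma \ref{bad}, its closure avoids the
two irrational rays, so it meets only finitely many sectors. Thus $\nu(W)$
has a minimum on the union of the sectors of the chain, and we may assume
that $\nu$ realizes it.

Suppose that $\nu=\nu_0$, and take a chart of the chain for which $a+c$ is
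least. If its seed has the initial degrees, then $\nu(W)\in\frac12\mathbb N$.
Otherwise, by Lemma \ref{seeds}, a substitution
$r\mapsto r+\lambda G^{d/c}$ lowers $d$. As $\nu(G^{d/c})=1$, the degree
$\nu$ lies in the sector of the new chart. We start again with the new
chain. This process stops, because $a+b+c+d$ decreases.

Suppose that $\nu\neq\nu_0$ is positive, say with $y_0>0$ and $y_1\geq0$.
Then $\nu$ is interior to the union of the sectors. Minimality means that
$r^\mu$ lies in the Newton polygon of $\bar f$, where $\mu=\nu(W)$. Write
$G=\alpha^a$, $r=\alpha\beta$ and $\bar\psi=\alpha^ch$. If $y_1>0$, then
$h=\beta^c$, and we put $c'=\infty$. If $y_1=0$, the extreme terms of $h$
are $\beta^c$ and $\alpha^{c'}$, with $c'=ad-c$. By the description of $B$,
the form $\bar f$ is a combination of elements
$$F^{m_1}(h/F)^{m_2}\alpha^{m_3}\beta^{m_4},\qquad m\in\mathbb N^4,\quad m_1m_2=0 .$$
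Let $M$ be the set of exponents which occur. The Newton polygon of $\bar f$
is the convex hull of the polygons of these elements. Given $v$ as above,
assign the weights $v_1,v_3,v_4$ to $F,\alpha,\beta$. All points of the
polygon then have weight at least $\min_M\langle m,v\rangle$, while $r^\mu$
has weight $\mu$. So $\mu(M,c,c')\le\mu$. Equality is attained for
$v=(\nu(F),\nu(h/F),\nu(\alpha),\nu(\beta))$, which is non-negative since
$\theta>0$. Thus $\mu\in\Gamma$.

There remain the frame degrees. Minimize over $\nu(G')\in[0,a]$. At an
endpoint the value is an integer. At an interior minimum, the same argument
applies to $\bar f\in K[\alpha,\beta]$, with $m_1=m_2=0$.
\end{proof}

From now on, $\nu\in\mathcal C$ realizes the minimum $\mu=\nu(W)$. We have
$\mu>0$. Indeed the elements of $B$ of degree zero lie in $\CC$, in $K$ or
in some $K[G']$, and $F$ is not algebraic over $\CC(x_1,x_2)$.

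Note that {\em the degree $\nu'$ of Proposition \ref{comp} cannot be
monomial in a chart}. If it were, Lemma \ref{bad} would give a point of
$\mathcal C$ with a value less than $\mu$.

\subsection{Positive points of sectors}

Suppose that $\nu$ is a positive point of a sector, and apply Proposition
\ref{comp}. By Lemma \ref{low}, $r''=\lambda r+h(F_n,F_{n+1})$. Here
$\lambda\ne0$, because a non-zero locally nilpotent derivation kills $F_n$
and $F_{n+1}$. Dropping the constant term of $h$ does not change
$\nu'(r'')$, and then $(F_n,F_{n+1},r'')$ is a chart. By (\ref{lc}), $\nu'$
is monomial in this chart, which is a contradiction.

\subsection{Interior frame degrees}

Suppose that $\nu$ is an interior degree of a frame $(G',r',s')$ over
$K=\CC(F)$.

\begin{lemma}\label{fibre}
Every degree $\kappa$ with $\kappa(F)\le0$ satisfies
$A(\kappa)\le\kappa(W)/\mu$. The inequality is strict if $\kappa$ is not
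trivial on $K$.
\end{lemma}

\begin{proof}
First let $\kappa$ be trivial on $K$. If it has a centre on $\Spec B_K$,
then $A(\kappa)<0\le\kappa(W)$. Otherwise we apply inversion of adjunction
on the compactification of this surface defined by $\nu$. It suffices to
show that the leading forms of the elements of degree $\mu$ in $W$ have no
common factor of multiplicity greater than $\mu$ in $\bar K[\alpha,\beta]$.

If $\alpha$ or $\beta$ is such a factor, a small change of $\nu(G')$ lowers
$\nu(W)$. Any other such factor has the form $\beta^i-\lambda\alpha^j$, and
its degree is less than $1=\nu(\alpha)+\nu(\beta)$. So $i=1$ or $j=1$, say
$i=1$. Its degree is then at least $1/2$, so it is the only such factor. It
is therefore stable under the Galois group of $K$, and under the group of
order $a$ whose invariants are $\gr_\nu B_K$. Hence $\lambda\in K$, and $a$
divides $j+1$. Replacing $r'$ by $r'-\lambda G'^{(j+1)/a}$, we obtain a
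frame in which the factor is $\beta$. This contradicts the minimality of
$\nu$.

Now suppose that $\kappa(F-\gamma)<0$ for some $\gamma\in\CC$. Regard
$\kappa$ as a disc in the $x_3$-line over the valued field $\CC(x_1,x_2)$.
Enlarging this disc gives
$$\kappa_\rho(f)=\max_i\,\big(\kappa(\delta^if)+i\rho\big).$$
These functions agree with $\kappa$ on $W$, and $A(\kappa_\rho)$ increases
strictly with the radius of the disc. Since $\delta F\ne0$, there is a
largest $\rho$ with $\kappa_\rho(F-\gamma)\le0$. For this value,
$\kappa_\rho$ is trivial on $K$. So
$A(\kappa)<A(\kappa_\rho)\le\kappa(W)/\mu$.
\end{proof}

Scale $G'$ and $s'$ so that they are primitive in $B$. Let $W_0$ be spanned
by $1$ and by powers of $G'$ and $s'$ of the same degree $N$. This system
has no base point on the plt compactification of $\Spec B_K$ used above. So
for $\kappa$ trivial on $K$ we have $A(\kappa)\le\kappa(W_0)/N$, with
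equality only for the multiples of $\nu$. Mixing a small multiple of this
inequality with that of Lemma \ref{fibre}, we see that $\nu$ is isolated.
Moreover $\bar\delta F\ne0$. Otherwise $\xi=\deg_{\bar\delta}$ would be
trivial on $K$, and the degrees (\ref{lift}) would violate Lemma \ref{fibre}.

So Proposition \ref{comp} applies. Since $\nu(G')+\nu(s')=a\ge4$, we may
assume that $\nu(s')>1$. Then $\nu(r'')=1$ gives $r''=\lambda r'+h(G')$,
with $\lambda\in K$ and $h\in K[G']$. As before $\lambda\ne0$, so $(G',r'')$
is part of a frame. Write $dF\wedge dG'\wedge dr''=\Pi(F)G'\omega$. By
(\ref{toric}),
$$0=\nu'(\omega/r'')\le(1-\deg\Pi)\,\nu'(F).$$
Hence $\deg\Pi\le1$. By Proposition \ref{recog} and (\ref{lc}), $\nu'$ is
monomial in a chart, which is a contradiction.

\subsection{Extreme frame degrees}

In the last case, we may assume that $\nu(G')=0$ and that $G'$ is primitive.
The ring $B\cap K[G']$ is the kernel of a locally nilpotent derivation. By
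(B) it is a polynomial ring, in which $F$ has a line as generic fibre. So it
is equal to $\CC[F,u]$, and $G'=a_1(F)u+a_0(F)$.

Define $\partial$ by $dF\wedge du\wedge df=(\partial f)\,\omega$, so that
$\nu=\deg_\partial$. By (B), we can choose $r'\in B$ such that $\partial r'$
generates $\partial(B)\cap\ker\partial$. Then $\partial r'=\Pi_0(F)G'$, and
$(G',r')$ is part of a frame with $\Pi=a_1\Pi_0$. Let $f\in W$ be general.
Put $n=\mu$ and $g=\partial^nf\in\CC[F,u]$, so that
$$f=\frac{g}{n!}\Big(\frac{r'}{\partial r'}\Big)^n+\text{lower powers of }r' .$$
Increasing $\nu(G')$ cannot lower $\nu(f)$. Therefore $\deg_ug\ge n$.

\begin{lemma}\label{div}
The element $(\partial r')^n$ divides $g^2$.
\end{lemma}

\begin{proof}
Let $\pi$ be a prime factor of $\partial r'$ in $\CC[F,u]$. Modulo $\pi$,
the element $r'$ does not belong to the residue field of $\pi$. Otherwise an
element $(h_1r'-h_2)/\pi$ would contradict the choice of $r'$. So, over the
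completed strict henselization of $\CC[F,u]_{(\pi)}$, there are two integral
points of $X$ at which $r'$ has distinct residues.

Their orbits for integral times are integral. Thus $f$, as a polynomial in
$r'$, has $\pi$-adic norm at most $1$ on two discs of radius $|\partial r'|$
lying in different residue classes. One of these classes contains at most
$n/2$ roots of $f$. Hence
$|g|\,|\partial r'|^{-n}\,|\partial r'|^{n/2}\le1$.
\end{proof}

Let $\kappa=\deg_\delta$. We have $\kappa(f)=0$ and $A(\kappa)=1$, so the
definition of $\partial$ gives
\begin{equation}\label{key}
\kappa(g)<n\,\kappa(dF\wedge du).
\end{equation}
Put $\rho=\kappa(dF\wedge du)-\kappa(F)$. For $h\in\CC[F,u]$, we have
$dF\wedge dh=h_u\,dF\wedge du$, whence
\begin{equation}\label{der}
\kappa(h)\ge\kappa(h_u)+\rho .
\end{equation}

Suppose that $\deg\Pi\ge2$. By Lemma \ref{div}, the leading coefficient of
$g$ in $u$ has degree at least $n$ in $F$. If $\rho\ge0$, iterating
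(\ref{der}) gives $\kappa(g)\ge n\kappa(F)+n\rho$. If $\rho<0$, then
$$2\kappa(g)\ge n\kappa(\Pi_0G')\ge n(\kappa(\Pi)+\rho)\ge2n(\kappa(F)+\rho).$$
Both conclusions contradict (\ref{key}). So $\deg\Pi\le1$. By Proposition
\ref{recog}, we may assume that $(F,G',r')$ is a chart, with $u=G'$ and
$\partial r'=FG'$.

Let $w$ be the weighted degree on $\CC[F,u]$ with the positive weights
$\kappa(F)$ and $\kappa(u)$. Put
$$2e=\kappa(F)+\kappa(u),\qquad \tau=2e-\kappa(dF\wedge du)\ge0 .$$
Then (\ref{key}) reads $\kappa(g)<n(2e-\tau)$. Lemma \ref{div} gives
$\kappa(g)\ge ne$, so $\tau<e$.

We claim that $w(g)<2ne$. This is clear if $\kappa=w$ on $\CC[F,u]$.
Otherwise the $\kappa$-leading forms of $F$ and $u$ satisfy an irreducible
binomial relation, of weight at least $e$. Let $m$ be its multiplicity in
the $w$-leading form of $g$. Applying (\ref{der}) $m$ times, as in
\cite{SU}, we get $\kappa(g)\ge w(g)-m\tau$. By Lemma \ref{div}, we also
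have $w(g)\ge(n+m)e$. If $m>n$, then
$\kappa(g)\ge ne+m(e-\tau)\ge n(2e-\tau)$, which is false. So $m\le n$, and
$w(g)\le\kappa(g)+n\tau<2ne$, as claimed.

For small $\epsilon>0$, the monomial degree with weights
$(\epsilon\kappa(F),\epsilon\kappa(u),1)$ lies in the sector of
$(F,G',r')$. Its value on $W$ is $n+\epsilon(w(g)-2ne)<\mu$. This last
contradiction proves Theorem \ref{two}. \qed

\section{An example}

The exotic nature of $X$ does not come from the type of the singularity of
$E$. Let $E'$ be the curve
$$p=1+u^5,\qquad q=u^4(1+u^5)^3,\qquad r=u(1+u^5)$$
in the same surface $G=0$. It is also smooth outside the origin, where it
has five branches $r=\lambda_i(p)p$ with distinct tangents. This time
$\lambda_i^5=p-1$, and these branches account for all the points of $E'$
over a general value of $p$. So the computation of Lemma \ref{local} is
valid globally. The modification with centre $E'$ is the hypersurface
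$tz=w^5-p+1$, which is $\CC^3$.

The seed of $E'$ has degrees $(5,6,4,1)$, and one mutation lowers $c$ to
$1$, so Lemma \ref{seeds} fails. For $E$, the additional point $(0,1,0)$
over $p=0$ raises $a$ from $5$ to $9$, and this makes the seed minimal.

We do not know whether $X\times\CC$ is isomorphic to $\CC^4$. Nor do we know
whether some exotic $\CC^3$ is homogeneous under the group generated by its
$\CP$-actions.

\end{document}
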